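\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}} \def\HH{{\mathbb H}} \def\TT{{\mathbb T}} \def\PP{{\mathbb P}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Lifting the Franks--Williams flow to torus bundles, and infinitely many non-transitive Anosov flows on one manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Franks and Williams built the first non-transitive Anosov flow, in dimension three, and proposed to obtain examples in higher dimensions on torus bundles over it. Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz showed that the proposed gluing fails, and asked whether any non-transitive Anosov flow is the base of a fiberwise Anosov flow. We prove that the Franks--Williams flow itself is such a base. More generally, so is the Franks--Williams double of the geodesic flow of any closed orientable hyperbolic $2$-orbifold along any finite set of closed orbits. We obtain explicit non-transitive examples on torus bundles of every dimension $4k+3\geq 7$, and $7$ is the least possible dimension. Moreover, in every dimension $4k+3\geq 11$ we construct a closed aspherical manifold carrying infinitely many non-transitive Anosov flows, no two of which are orbit equivalent.
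\end{abstract}

\section{Introduction}

Smale \cite{Sm} asked whether Anosov systems are transitive. For diffeomorphisms the question is open. For flows, Franks and Williams \cite{FW} gave a counterexample on the \emph{Franks--Williams manifold} $M_0$, the double of the figure eight knot exterior $N_0$. In dimension three much is now known about such flows, and about how many Anosov flows a manifold can carry. B\'eguin, Bonatti and Yu \cite{BBY} developed a general gluing theory. Yang and Yu \cite{YY} proved that $M_0$ carries exactly one non-transitive Anosov flow up to orbit equivalence. Gabai and Li \cite{GL}, and Bowden and Colin \cite{BC}, proved that a closed hyperbolic $3$-manifold carries only finitely many Anosov flows.

Far less is known in higher dimensions. Franks and Williams asserted that their example extends to torus bundles over $M_0$. The extension would be a \emph{fiberwise Anosov flow}: a flow on a $\TT^d$-bundle which covers a flow on the base, and which is affine and uniformly hyperbolic along the fibers. Such a flow is Anosov when its base is. The present state of the subject is as follows, where $s$ and $u$ denote the strong stable and strong unstable dimensions.
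\begin{itemize}
\item Verjovsky \cite{Ve} proved that Anosov flows of codimension one are transitive in dimension at least four.
\item Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz \cite{BBGRH} showed that the higher dimensional gluing of \cite{FW} cannot be made transverse. They proved that a fiberwise Anosov flow over a non-transitive $3$-dimensional Anosov flow must have $s=u\geq3$. By a different surgery, on geodesic flows of hyperbolic manifolds, they obtained non-transitive flows in all odd dimensions.
\item Tomter \cite{To} constructed algebraic fiberwise Anosov flows over geodesic flows; see also Zhang \cite{Z2}. A construction over a finite cover of the transitive Bonatti--Langevin flow was proposed in \cite{Z1}. Paulet and Zhang \cite{PZ} found obstructions, and asked which $3$-dimensional Anosov flows occur as bases.
\item Fenley, Mann and Potrie \cite{FMP} found the first closed manifolds with infinitely many Anosov flows. Their flows have codimension one in dimension four, so they are transitive.
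\end{itemize}
These works leave open whether the plan of Franks and Williams can be carried out at all. Question 2.9 of \cite{BBGRH} asks whether there is a fiberwise Anosov flow over \emph{any} non-transitive Anosov flow.

\subsection{Main results}

Our first result answers this question, with the original flow as the base.

\begin{theorem}\label{t.FW}
Every non-transitive Anosov flow on $M_0$, in particular the Franks--Williams flow, is the base of a fiberwise Anosov flow.
\end{theorem}

With another base, the fiber can be as small as the obstruction of \cite{BBGRH} permits.

\begin{theorem}\label{t.dim}
There is a non-transitive Anosov flow on a closed $3$-manifold which, for every $k\geq1$, is the base of a fiberwise Anosov flow with fiber $\TT^{4k}$. The latter is a non-transitive Anosov flow in dimension $4k+3$, with $s=u=2k+1$.
\end{theorem}

The third result shows that nothing like the uniqueness theorem of \cite{YY} holds for non-transitive flows in higher dimensions: even finiteness fails. To our knowledge, these are the first manifolds with infinitely many non-transitive Anosov flows.

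\begin{theorem}\label{t.inf}
For every $k\geq2$ there is a closed aspherical manifold of dimension $4k+3$ carrying infinitely many non-transitive Anosov flows, no two of which are orbit equivalent.
\end{theorem}

Let us sketch the proofs. The base is the union of an attracting piece and a time-reversed copy of it, glued along transverse tori. The difficulty is to make the fiberwise stable space of the first piece transverse to the fiberwise unstable space of the second. In \cite{FW} the monodromy on each piece is cyclic. Both spaces are then constant, and they coincide along the torus. We proceed differently, in three steps.
\begin{enumerate}
\item We derive the attractor from a geodesic flow instead of a suspension. For $N_0$ this loses nothing, because $N_0$ is the exterior of a closed orbit of the geodesic flow of the $(2,3,7)$ orbifold.
\item On each piece we use a Fuchsian monodromy preserving a lattice in $\CC^2$, as in Tomter's example. The stable space now varies. It moves along the circle $\RR\PP^1\subset\CC\PP^1$.
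\item We glue the bundles by an integral matrix which commutes with the monodromy of the torus but does not preserve the real structure. This is a form of bending, in the sense of Thurston and of Johnson and Millson \cite{JM}. Afterwards the two spaces can only meet at a point lying on a compact leaf of both boundary foliations. There is no such point.
\end{enumerate}
For Theorem \ref{t.inf} we tensor the monodromy with a unipotent representation and apply a Dehn twist of the base. This keeps the manifold and changes the flow.

\subsection{Generalizations}

In Section \ref{s.double} we associate a non-transitive Anosov flow, the \emph{double}, with a geodesic flow and a non-empty finite set of its closed orbits. Theorem \ref{t.FW} will follow from the next statement, which has no arithmetic hypothesis.

\begin{theorem}\label{t.gen}
Let $\Gamma$ be a cocompact lattice in $SL(2,\RR)$, and let $K$ be a non-empty finite union of closed orbits of the geodesic flow on $\Gamma\backslash SL(2,\RR)$. Then the double of this flow along $K$ is the base of a fiberwise Anosov flow.
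\end{theorem}

\subsection{Further questions}

All our flows have $s=u$. By \cite{BBGRH} this is forced for fiberwise flows over non-transitive $3$-dimensional flows. So we do not settle the assertion of \cite{FW} for $s\neq u$, and in particular we give no example in even dimension. Within the fiberwise setting, three questions remain.

\begin{question}
Can the fiber over a non-transitive $3$-dimensional Anosov flow have dimension $d\equiv2 \pmod 4$, $d\geq 6$?
\end{question}

\begin{question}
Yang and Yu also classify the non-transitive Anosov flows on the other gluings of two copies of $N_0$. Which of these are bases of fiberwise Anosov flows?
\end{question}

\begin{question}
Does some closed $7$-manifold carry infinitely many non-transitive Anosov flows?
\end{question}

\section{Preliminaries}

An \emph{orbit equivalence} is a homeomorphism sending oriented orbits to oriented orbits.

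\subsection{Hyperbolic linear flows}

Let $\psi_t$ be a flow on a compact connected manifold $B$, and let $E\to B$ be a Euclidean vector bundle. A \emph{linear flow} over $\psi_t$ is a continuous flow $\Psi_t$ on $E$ which covers $\psi_t$ and is linear on fibers. It is \emph{hyperbolic} if there are a continuous invariant splitting $E=E^s\oplus E^u$ and constants $C,c>0$ such that the norms of $\Psi_t|_{E^s}$ and $\Psi_{-t}|_{E^u}$ are at most $Ce^{-ct}$ for $t\geq0$.

A non-singular vector field $Z$ on a closed manifold $B$ is Anosov if and only if its \emph{linear Poincar\'e flow}, induced by the derivative on $TB/\RR Z$, is hyperbolic \cite{Do}.

For any linear flow, let $E^s_x$ (resp. $E^u_x$) denote the space of vectors of $E_x$ whose forward (resp. backward) orbit is bounded. The next criterion goes back to Sacker and Sell \cite{SS} and Ma\~n\'e \cite{Ma}. We include its short proof.

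\begin{lemma}\label{l.crit}
A linear flow is hyperbolic if and only if $E_x=E^s_x\oplus E^u_x$ for every $x\in B$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Assume it holds. Then no nonzero vector has a bounded orbit. By compactness of the unit sphere bundle, there is $t_0>0$ with $\max_{|t|\leq t_0}|\Psi_tv|\geq2|v|$ for all $v$.

For $v\in E^s_x$ put $\mu(t)=\sup_{\tau\geq t}|\Psi_\tau v|$. The choice of $t_0$ gives $\mu(t+t_0)\leq\mu(t)/2$. In particular $\mu(0)=\max_{0\leq\tau\leq t_0}|\Psi_\tau v|\leq C|v|$, with $C$ independent of $v$. Hence $|\Psi_tv|\leq 2C\,2^{-t/t_0}|v|$ for $t\geq 0$. The same holds for $E^u$ in negative time.

These uniform estimates show that $E^s$ and $E^u$ are closed subsets of $E$. Their dimensions are upper semicontinuous and have constant sum. So they are continuous subbundles.
\end{proof}

\begin{definition}
Let $U\subset B$ be compact, with $\psi_t(U)\subset U$ for $t\geq0$. A continuous subbundle $F\subset E|_U$ is a \emph{stable subbundle over $U$} if it is forward invariant and there are $C,c>0$ such that, for $t\geq0$,
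\[
|\Psi_tv|\leq Ce^{-ct}|v| \quad (v\in F),\qquad
|\Psi_t\bar v|\geq C^{-1}e^{ct}|\bar v|\quad(\bar v\in E|_U/F).
\]
\end{definition}

\begin{lemma}\label{l.glue}
Suppose that a closed hypersurface $T$ cuts $B$ into two compact pieces $U^+$ and $U^-$, and that $\psi_t$ crosses $T$ transversely from $U^-$ to $U^+$. Let $F^+$ be a stable subbundle for $\Psi_t$ over $U^+$, and let $F^-$ be a stable subbundle for $\Psi_{-t}$ over $U^-$. If $E_x=F^+_x\oplus F^-_x$ for all $x\in T$, then $\Psi_t$ is hyperbolic.
\end{lemma}

\begin{proof}
We have $E^s=F^+$ over $U^+$ and $E^u=F^-$ over $U^-$. So the condition of Lemma \ref{l.crit} holds on $T$, and by invariance on every orbit that meets $T$.

Any other orbit lies in one piece, say $U^+$. Let $x$ be a point on it. Nonzero vectors of $F^+_x$ have unbounded backward orbits. It remains to lift each $\bar v\in E_x/F^+_x$ to a vector of $E^u_x$.

Let $v_n$ be the lift of $\bar v$ for which $\Psi_{-n}v_n$ is orthogonal to $F^+$. Then $|\Psi_{-n}v_n|\leq Ce^{-cn}|\bar v|$. Hence $w_n=\Psi_{-n}(v_{n+1}-v_n)$, which lies in $F^+$, has norm $O(e^{-cn})$. So $v_n$ converges to a lift $v$ of $\bar v$, and
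\[
\Psi_{-m}v=\Psi_{-m}v_m+\sum_{n\geq m}\Psi_{n-m}w_n
\]
is bounded for $m\geq0$.
\end{proof}

\subsection{Torus bundles}

A \emph{lattice bundle} over a closed manifold $B$ is a flat vector bundle $E$ with a parallel family of lattices in its fibers. Up to isomorphism it is given by its monodromy $\pi_1(B)\to GL(d,\ZZ)$. Our bundles will all have a parallel complex structure, so their monodromy lies in $SL(d,\ZZ)$. Dividing each fiber by its lattice gives a $\TT^d$-bundle $M_E\to B$.

Given a smooth flow $\psi_t$ on $B$, parallel transport along its orbits defines a linear flow $\Psi_t$ on $E$ and a smooth flow $\Phi_t$ on $M_E$. We say that $E$ is \emph{hyperbolic over $\psi_t$} if $\Psi_t$ is hyperbolic. In that case $\Phi_t$ is a fiberwise affine Anosov flow in the sense of \cite{BBGRH}.

\begin{lemma}\label{l.bundle}
Let $E$ be a lattice bundle which is hyperbolic over $\psi_t$.
\begin{enumerate}
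\item If $\psi_t$ is Anosov, so is $\Phi_t$. If $\psi_t$ is not transitive, neither is $\Phi_t$.
\item The pull-back of $E$ by an orbit equivalence from a flow $\psi'_t$ to $\psi_t$ is hyperbolic over $\psi'_t$.
\item If $\psi_t$ is the lift of a flow $\psi'_t$ under a finite covering $\pi:B\to B'$, then the lattice bundle with fibers $\bigoplus_{y\in\pi^{-1}(x)}E_y$ is hyperbolic over $\psi'_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flat connection identifies $TM_E$ with the pull-back of $TB\oplus E$, and $D\Phi_t$ with $D\psi_t\oplus\Psi_t$. Also, a dense orbit of $\Phi_t$ would project to a dense orbit of $\psi_t$. This proves item 1. The condition in Lemma \ref{l.crit} depends neither on the norm nor on the parametrization of the orbits, which gives item 2. For item 3, take the direct sums of the stable spaces and of the unstable spaces.
\end{proof}

\subsection{An arithmetic group and its markings}

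Write $G=SL(2,\RR)$ and
\[
a_t=\mat{e^{t/2}}00{e^{-t/2}},\qquad n^+_p=\mat1p01,\qquad n^-_q=\mat10q1 .
\]
Right multiplication by these subgroups is generated by left-invariant vector fields $X$, $V^s$, $V^u$, with
\[
[X,V^s]=V^s,\qquad [X,V^u]=-V^u,\qquad [V^s,V^u]=2X .
\]
For a cocompact lattice $\Gamma<G$, the flow of $X$ on the closed manifold $W=\Gamma\backslash G$ is the \emph{geodesic flow}. If $-I\in\Gamma$, then $W$ is the unit tangent bundle of the orbifold $\Gamma\backslash\HH^2$. The forward and backward endpoints of the geodesic through $g\in G$ are $g[e_1]$ and $g[e_2]$ in $\RR\PP^1$.

Let $\mathcal O$ be the ring of integers of $\QQ(i,\sqrt3)$. Let $\sigma$ be the automorphism which fixes $i$ and sends $\sqrt3$ to $-\sqrt3$. Put $\zeta=e^{2\pi i/3}\in\mathcal O$, so that $\zeta^\sigma=\bar\zeta$. Define
\[
\Gamma_0=\left\{\mat bc{-c^\sigma}{b^\sigma}: b,c\in\ZZ[\sqrt3],\ bb^\sigma+cc^\sigma=1\right\},\qquad
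\Delta=\mat\zeta00{\bar\zeta},
\]
\[
L=\{(z,iz^\sigma):z\in\mathcal O\}\subset\CC^2 .
\]

\begin{lemma}\label{l.arith}
The group $\Gamma_0$ is a cocompact lattice in $G$. The set $L$ is a lattice in $\CC^2$, preserved by $\Gamma_0$, by $\Delta$ and by multiplication by $i$.
\end{lemma}

\begin{proof}
$\Gamma_0$ is the group of norm one elements of an order in the indefinite rational quaternion algebra $(3,-1)$. This is a division algebra, since $x^2+y^2=3(z^2+w^2)$ has no nonzero integer solution. Hence $\Gamma_0$ is discrete and cocompact \cite[Chapter 5]{Ka}.

The maps $z\mapsto z$ and $z\mapsto z^\sigma$ are the two non-conjugate complex embeddings of the field, so $L$ is a lattice. The displayed element of $\Gamma_0$ sends $(z,iz^\sigma)$ to $(w,iw^\sigma)$, where $w=bz+icz^\sigma$. The maps $\Delta$ and $i$ act by multiplying $z$ by the units $\zeta$ and $i$.
\end{proof}

Note that $\Gamma_0$ contains $-I$, the diagonal matrix with entries $2\pm\sqrt3$, and the matrix $J$ given by $b=0$, $c=1$. In particular the orbit $\gamma_0=\{\Gamma_0a_t\}$ is closed, and $Ja_tJ^{-1}=a_{-t}$.

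A \emph{marking} of a cocompact lattice $\Gamma<G$ is a homomorphism $\iota:\Gamma\to\Gamma_0$ of one of the following kinds:
\begin{itemize}
\item the inclusion, if $\Gamma\subset\Gamma_0$;
\item an isomorphism onto a subgroup of finite index, if $\Gamma$ is torsion-free.
\end{itemize}
A marking defines a lattice bundle $E_\iota=\Gamma\backslash(G\times\CC^2)$ over $W$, of real rank $4$. Here $\Gamma$ acts on $\CC^2$ through $\iota$, the lattice is $L$, and constant sections are parallel. The next lemma is the familiar fact that Fuchsian representations are Anosov \cite{La}.

\begin{lemma}\label{l.fuchs}
There is an $\iota$-equivariant homeomorphism $\xi$ of $\RR\PP^1$ such that $E_\iota$ is hyperbolic over the geodesic flow, and its stable space at $g$ is the complex line spanned by $\xi(g[e_1])$.
\end{lemma}

\begin{proof}
If $\iota$ is the inclusion, let $\xi$ be the identity and use the invariant norm $|v|_g=|g^{-1}v|$. Transport from $g$ to $ga_t$ multiplies the norm of $ge_1$ by $e^{-t/2}$ and that of $ge_2$ by $e^{t/2}$.

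In the second case, $\Gamma$ and $\iota(\Gamma)$ are the groups of two closed hyperbolic surfaces, and $E_\iota$ descends to the unit tangent bundle of the first. The isomorphism $\iota$ induces a boundary homeomorphism $\xi$. It also induces an orbit equivalence between the two geodesic flows, acting by $\xi$ on endpoints \cite{Gr}. Apply the first case to $\iota(\Gamma)$, and then item 2 of Lemma \ref{l.bundle}.
\end{proof}

\section{Doubles of geodesic flows}\label{s.double}

In this section we carry out the construction of Franks and Williams starting from a geodesic flow. This variant is well known; see \cite{BBY}. We give the details because we need the coordinates.

\subsection{The attracting piece}

Let $K=\gamma_1\cup\dots\cup\gamma_l$ be a union of distinct closed orbits in $W=\Gamma\backslash G$. Let $\ell_j$ be the period of $\gamma_j$, and choose $g_j\in G$ with $\Gamma g_j\in\gamma_j$. Then $g_ja_{\ell_j}g_j^{-1}\in\Gamma$. For small $\varepsilon$, the maps
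\begin{equation}\label{e.chart}
(t,p,q)\longmapsto\Gamma g_j\,a_t\,n^-_q\,n^+_p,\qquad t\in\RR/\ell_j\ZZ,\quad p^2+q^2<\varepsilon^2,
\end{equation}
parametrize disjoint tubular neighborhoods of the $\gamma_j$. In these coordinates
\[
X=\partial_t-p\,\partial_p+q\,\partial_q,\qquad V^s=\partial_p .
\]
We write $p=r\cos\theta$ and $q=r\sin\theta$.

Fix a smooth function $\beta(r)$ which equals $2$ for $r\leq\varepsilon/3$, equals $0$ for $r\geq2\varepsilon/3$, and has $\beta'<0$ in between. Put $f=\beta(r)p$ in the tubes and $f=0$ elsewhere. The DA vector field is
\[
Y=X+fV^s .
\]
In the tubes its equations are $\dot t=1$, $\dot p=(\beta-1)p$, $\dot q=q$. Let $r_1=\varepsilon/4$, and let $U$ be the complement in $W$ of the tubes $\{r<r_1\}$. Its boundary consists of tori $T_j$ with coordinates $(t,\theta)$. On them $\dot r=r$, so $Y$ points into $U$.

\begin{lemma}\label{l.DA}
The line field $(\RR Y\oplus\RR V^s)/\RR Y$ is a stable subbundle over $U$ for the linear Poincar\'e flow of $Y$. Under the identification of $TW/\RR Y$ with the tangent plane of $T_j$, it is the kernel of $\cos\theta\,d\theta-\sin\theta\,dt$.
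\end{lemma}

\begin{proof}
Put $\kappa=-1+V^sf$. The bracket relations give
\[
[Y,V^s]=-\kappa V^s,\qquad [Y,V^u]\equiv-V^u \pmod{\RR X\oplus\RR V^s}.
\]
So the plane field $\RR Y\oplus\RR V^s=\RR X\oplus\RR V^s$ is invariant, and the quotient of $TW$ by it is expanded by the factor $e^t$. The vector $V^s$ is multiplied by $\exp\int\kappa$, the integral being taken along the orbit.

Let $\Lambda=\bigcap_{t\geq0}Y_t(U)$. We claim that $\kappa<0$ on $\Lambda$. Outside the tubes $\kappa=-1$. Inside them,
\[
\kappa=\beta-1+p^2\beta'(r)/r .
\]
Let $r_0$ be defined by $\beta(r_0)=1$. Then $\kappa<0$ unless $r<r_0$, or $r=r_0$ and $p=0$. Since $r\dot r=(\beta-1)p^2+q^2$, in both exceptional cases the backward orbit converges to $K$. Such points are not in $\Lambda$, which proves the claim.

The compact sets $Y_t(U)$ decrease to $\Lambda$. So $\kappa\leq-c<0$ on $Y_{t_0}(U)$ for some $t_0$, and $V^s$ is uniformly contracted over $U$.

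Finally, in a tube the plane field is the kernel of $dq-q\,dt$. On $T_j$ this form equals $r_1(\cos\theta\,d\theta-\sin\theta\,dt)$.
\end{proof}

\subsection{The double}

Take two copies $U^+$ and $U^-$ of $U$, carrying $Y$ and $-Y$ respectively. Glue each torus $T_j\subset\partial U^-$ to $T_j\subset\partial U^+$ by the quarter turn
\[
\varphi(t,\theta)=(t,\theta+\pi/2).
\]
Use the flow to define the collars. We obtain a smooth flow $\psi_t$ on a closed orientable manifold $B$, which we call the \emph{double along $K$}. Since $\varphi$ is isotopic to the identity, $B$ is homeomorphic to the topological double of $U$.

\begin{proposition}\label{p.double}
The flow $\psi_t$ is a non-transitive Anosov flow.
\end{proposition}

\begin{proof}
Lemma \ref{l.DA} provides line fields $F^\pm$ over $U^\pm$ as in Lemma \ref{l.glue}. In the coordinates of $\partial U^+$ they are the kernels of
\[
\cos\theta\,d\theta-\sin\theta\,dt\qquad\text{and}\qquad\sin\theta\,d\theta+\cos\theta\,dt .
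\]
These forms are independent everywhere, so $\psi_t$ is Anosov. Each orbit crosses $\partial U^+$ at most once, so no orbit is dense.
\end{proof}

\subsection{The Franks--Williams flow is a double}

We use two known results.

\begin{theorem}[Dehornoy \cite{De}]\label{t.De}
The geodesic flow of the hyperbolic $(2,3,7)$ orbifold has a closed orbit whose exterior is the once-punctured torus bundle with monodromy $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, that is, $N_0$.
\end{theorem}

This is the dynamical form of the classical fact that $+1$ surgery on the figure eight knot gives the unit tangent bundle of that orbifold.

\begin{theorem}[Yang and Yu {\cite[Theorem 1.1]{YY}}]\label{t.YY}
Any two non-transitive Anosov flows on $M_0$ are orbit equivalent.
\end{theorem}

The double along the orbit of Theorem \ref{t.De} lives on the topological double of $N_0$, which is $M_0$. Together with Proposition \ref{p.double} and Theorem \ref{t.YY}, this gives:

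\begin{proposition}\label{p.FW}
Every non-transitive Anosov flow on $M_0$ is orbit equivalent to the double of the geodesic flow of the $(2,3,7)$ orbifold along one closed orbit.\qed
\end{proposition}

\section{Non-transitive fiberwise Anosov flows}\label{s.bend}

In this section we keep the notation of Section \ref{s.double}, and we assume that $\Gamma$ has a marking $\iota$. Let $F\subset E_\iota$ be the complex line bundle whose fiber at $g$ is spanned by $\xi(g[e_1])$.

\subsection{The bundle over the attracting piece}

\begin{lemma}\label{l.stable}
$F$ is a stable subbundle over $U$ for parallel transport along $Y$.
\end{lemma}

\begin{proof}
The matrices $a_t$ and $n^+_p$ fix $[e_1]$. So $F$ is parallel along $X$ and along $V^s$, hence along $Y$.

The lifted $Y$-orbit of $g$ is $t\mapsto g\,a_t\,n^+_{x(t)}$, where $x(0)=0$ and $\dot x=f-x$, with $f$ evaluated along the orbit. Hence $|x(t)|\leq\sup|f|$ for $t\geq0$. Thus transport along $Y$ for time $t$ equals transport along $X$ for time $t$, followed by transport along a $V^s$-segment of bounded length. The second map preserves $F$. By compactness of $W$, its norm and the norm of its inverse are uniformly bounded. The two required estimates now follow from Lemma \ref{l.fuchs}.
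\end{proof}

Next we describe $F$ along the boundary. Let $A_j=\iota(g_ja_{\ell_j}g_j^{-1})$. Choose real vectors $v_j^+$ and $v_j^-$ spanning $\xi(g_j[e_1])$ and $\xi(g_j[e_2])$. By equivariance they are eigenvectors of $A_j$. The eigenvalues $\alpha_j$ and $\alpha_j^{-1}$ are real, and they are distinct because $A_j$ has infinite order. Lifting the chart \eqref{e.chart} to $G$, we get
\begin{equation}\label{e.boundary}
E_\iota|_{T_j}=(\RR\times S^1\times\CC^2)\,/\,(t,\theta,v)\sim(t+\ell_j,\theta,A_jv).
\end{equation}

\begin{lemma}\label{l.tilt}
There is a function $b_j:\RR\to\RR$, vanishing only at $0$, such that in \eqref{e.boundary} the line $F$ at $(t,\theta)$ is spanned by
\[
v_j^++b_j(r_1e^{-t}\sin\theta)\,v_j^- .
\]
\end{lemma}

\begin{proof}
We have $a_tn^-_qn^+_p[e_1]=[e_1+ye_2]$ with $y=e^{-t}q$. The map $\xi$ is injective and takes values in the real projective line. So $\xi(g_j[e_1+ye_2])$ is a real line, different from $[v_j^-]$, and equal to $[v_j^+]$ only for $y=0$.
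\end{proof}

\subsection{Bending along the transverse tori}

Fix $m\geq1$. We identify $(\CC^2)^m$ with $\CC^2\otimes\CC^m$, and let $A_j$ act on the first factor. A complex linear map $D$ which commutes with $A_j$ preserves its two eigenspaces. So it has the form
\[
D(v_j^\pm\otimes w)=v_j^\pm\otimes D^\pm w .
\]

\begin{definition}
A \emph{bending matrix} for $\gamma_j$ is a complex linear automorphism $D$ of $(\CC^2)^m$ such that:
\begin{enumerate}
\item $D(L^m)=L^m$;
\item $D$ commutes with $A_j$;
\item $(D^+)^{-1}D^-$ has no real eigenvalue.
\end{enumerate}
\end{definition}

Suppose that we have a bending matrix $D_j$ for each $j$. Put the bundle $E_\iota^{\oplus m}$ over each of $U^+$ and $U^-$. Glue the second to the first over $T_j$ by
\[
(t,\theta,v)\longmapsto(t,\theta+\pi/2,D_jv).
\]
By conditions 1 and 2, this is a well defined isomorphism of lattice bundles covering $\varphi$. We obtain a lattice bundle $E$ of real rank $4m$ over $B$. The following proposition is the key step of the paper.

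\begin{proposition}\label{p.bend}
The bundle $E$ is hyperbolic over $\psi_t$. Its stable and unstable subbundles have real rank $2m$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.stable}, the copies $F^\pm$ of $F^{\oplus m}$ over $U^\pm$ are stable subbundles for $\Psi_{\pm t}$. Both have complex dimension $m$. By Lemma \ref{l.glue}, it suffices to show that they meet trivially along each $T_j$.

The point $(t,\theta)$ of $\partial U^+$ is glued to the point $(t,\theta-\pi/2)$ of $\partial U^-$. By Lemma \ref{l.tilt}, at this point
\begin{align*}
F^+&=\{v_j^+\otimes w+b\,v_j^-\otimes w : w\in\CC^m\}, & b&=b_j(r_1e^{-t}\sin\theta),\\
F^-&=\{v_j^+\otimes D_j^+w+b'\,v_j^-\otimes D_j^-w : w\in\CC^m\}, & b'&=b_j(-r_1e^{-t}\cos\theta).
\end{align*}
The numbers $b$ and $b'$ are real, and they are not both zero. A nonzero vector in $F^+\cap F^-$ would give $w\neq0$ with
\[
b\,D_j^+w=b'\,D_j^-w .
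\]
If $b'=0$, this forces $b=0$, which is impossible. If $b'\neq0$, then $b/b'$ is a real eigenvalue of $(D_j^+)^{-1}D_j^-$, contrary to condition 3.
\end{proof}

It remains to find bending matrices.

\begin{lemma}\label{l.D}
\begin{enumerate}
\item If $\iota$ is the inclusion and $g_j\in\Gamma_0$, then $g_j\Delta g_j^{-1}$ is a bending matrix for $\gamma_j$, with $m=1$.
\item For every marking and every closed orbit $\gamma_j$, the block matrix
\[
D=\mat I{iA_j}0I\mat I0{A_j}I
\]
is a bending matrix, with $m=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In item 1 the matrix preserves $L$ by Lemma \ref{l.arith}. It commutes with $A_j=g_ja_{\ell_j}g_j^{-1}$. We have $D^+=\zeta$ and $D^-=\bar\zeta$, and $\bar\zeta/\zeta$ is not real.

In item 2, both factors and their inverses preserve $L^2$, because $A_j$ and $i$ preserve $L$. Both factors commute with $A_j$. We have $D^\pm=P(\alpha_j^{\pm1})$, where
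\[
P(z)=\mat1{iz}01\mat10z1 .
\]
Put $\delta=\alpha_j^{-1}-\alpha_j$, a nonzero real number. Then $(D^+)^{-1}D^-$ is conjugate to $P(\delta)$. It has determinant $1$ and trace $2+i\delta^2$. If it had a real eigenvalue $e$, its trace would be the real number $e+e^{-1}$.
\end{proof}

\subsection{End of the proofs of Theorems \ref{t.dim}, \ref{t.gen} and \ref{t.FW}}

\begin{proof}[Proof of Theorem \ref{t.dim}]
Take $\Gamma=\Gamma_0$, $K=\gamma_0$, $g_1=I$ and $D_1=\Delta$. By Propositions \ref{p.double} and \ref{p.bend}, the double is a non-transitive Anosov flow, and there is a hyperbolic lattice bundle $E$ of rank $4$ over it. Apply item 1 of Lemma \ref{l.bundle} to $E^{\oplus k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.gen}]
Choose torsion-free subgroups of finite index in $\Gamma$ and in $\Gamma_0$. They are the groups of closed orientable surfaces, of genera $g$ and $g'$. Pass to subgroups of index $g'-1$ and $g-1$ respectively. The genera become equal. We thus obtain a subgroup $\Gamma_1<\Gamma$ of finite index which has a marking.

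Let $K_1$ be the preimage of $K$ in $\Gamma_1\backslash G$. The charts \eqref{e.chart}, the field $Y$ and the map $\varphi$ all lift. So the double along $K_1$ is a finite cover of the double along $K$. By item 2 of Lemma \ref{l.D} and Proposition \ref{p.bend}, there is a hyperbolic lattice bundle over the cover. Item 3 of Lemma \ref{l.bundle} then gives one over the double along $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.FW}]
By Proposition \ref{p.FW}, the flow is orbit equivalent to a double. Pull back the lattice bundle constructed in the previous proof, and apply item 2 of Lemma \ref{l.bundle}.
\end{proof}

\section{Infinitely many flows on one manifold}

This section proves Theorem \ref{t.inf}. We first choose a double with a suitable Dehn twist. Then we build the flows, and finally we tell them apart.

\subsection{The base and the twist}

Choose a subgroup of finite index in $\Gamma_0$ which contains $-I$ and has torsion-free image in $PSL(2,\RR)$. The axis of $a_t$ projects to a closed geodesic of the associated surface. By Scott's theorem \cite{Sc}, this geodesic has a simple lift in some finite cover. If the lift does not separate, pass to the double cover dual to it and take its full preimage.

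We obtain a closed surface $S=\Gamma\backslash\HH^2$, with $-I\in\Gamma\subset\Gamma_0$. It is cut by one or two simple closed geodesics into two subsurfaces $S'$ and $S''$ of positive genus. Orient these geodesics as the boundary of $S'$, and let $K\subset W=T^1S$ be the corresponding union of closed orbits. The element $J\in\Gamma_0$ reverses the axis of $a_t$. So, whichever orientations occur, each component of $K$ contains a point $\Gamma g_j$ with $g_j\in\Gamma_0$.

\begin{lemma}\label{l.omega}
There is a class in $H^1(W\setminus K;\ZZ)$ which is nonzero on the circle fibers over the interior of $S'$, or on those over the interior of $S''$.
\end{lemma}

\begin{proof}
The Euler number of $W\to S$ is not zero, so $H_1(W;\QQ)\to H_1(S;\QQ)$ is an isomorphism. Hence there are $N\geq1$ and an integral $2$-chain $C$ with $\partial C=NK$. Intersection with $C$ defines a class on $W\setminus K$. Up to a global sign, its value on the fiber over $x$ is the multiplicity at $x$ of the projection of $C$. That projection has boundary $N\partial S'$. So the values over $S'$ and over $S''$ differ by $\pm N$.
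\end{proof}

On a side where this class is nonzero on the fibers, choose two simple closed geodesics $c$ and $c'$ in the interior, meeting once. Choose a thin annulus around $c$, and let $\mathbf f$ be a fiber over it. Take $\varepsilon$ so small that the tubes around $K$ miss the fibers over the annulus and over $c'$.

Let $(B,\psi_t)$ be the double along $K$. Let $E$ be the hyperbolic lattice bundle of rank $4$ given by item 1 of Lemma \ref{l.D} and Proposition \ref{p.bend}. The geodesic $c'$, with either orientation, gives a closed orbit $\gamma'\subset U^+$ of $\psi_t$.

Put the class of Lemma \ref{l.omega} on both $U^+$ and $U^-$. The two copies agree on the common boundary, because $\varphi$ is isotopic to the identity. By the Mayer--Vietoris sequence, they extend to a class $\omega\in H^1(B;\ZZ)$ with $\omega(\mathbf f)\neq0$, where $\mathbf f\subset U^+$.

Let $\lambda:S\to\RR/\ZZ$ be a smooth function which vanishes outside the annulus and winds once across it. Regard $\lambda$ as a function on $U^+$, extend it by zero to $B$, and let $\eta\in H^1(B;\ZZ)$ be its class. Then $\eta(\gamma')=\pm1$ and $\eta(\mathbf f)=0$. Let $R(\phi)\in SO(2)\subset G$ be the rotation matrix of angle $\phi$. Define a diffeomorphism $h$ of $B$ by
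\[
h(\Gamma g)=\Gamma g\,R(2\pi\lambda(\Gamma g))\quad\text{on }U^+,\qquad h=\mathrm{id}\quad\text{on }U^- .
\]

\begin{lemma}\label{l.twist}
The lattice bundles $h^*E$ and $E$ are isomorphic. The classes $\omega_n=(h^n)^*\omega$ satisfy $|\omega_n(\gamma')|\to\infty$.
\end{lemma}

\begin{proof}
The formula for $h$ defines a $\Gamma$-equivariant map $\tilde h$ of $G$. The map $(g,v)\mapsto(\tilde h(g),v)$ descends to an automorphism of the lattice bundle $E_\iota$ which is the identity wherever $\lambda=0$. So it extends to an automorphism of $E$ covering $h$.

The circle $SO(2)$ goes twice around each fiber of $T^1S$. With a suitable orientation of $\mathbf f$, it follows that $h$ acts on $H_1(B)$ by $z\mapsto z+2\eta(z)\mathbf f$. Since $\eta(\mathbf f)=0$, we get $\omega_n=\omega+2n\,\omega(\mathbf f)\,\eta$.
\end{proof}

\subsection{The flows}

Let $Q_n$ be the lattice bundle of rank $2$ over $B$ whose monodromy along a loop $z$ is
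\[
\mat1{\omega_n(z)}01 .
\]
Fix $k\geq2$ and put
\[
E_n=(E\otimes_\RR Q_n)\oplus E^{\oplus(k-2)} .
\]
This is a lattice bundle of rank $4k$.

Parallel transport in $Q_n$ along an orbit segment of length $t$ has norm $O(1+t)$, and so does its inverse. Hence $(E^s\otimes Q_n)\oplus(E^u\otimes Q_n)$ is a hyperbolic splitting of $E\otimes Q_n$. So $E_n$ is hyperbolic over $\psi_t$. By Lemma \ref{l.bundle}, it defines a non-transitive Anosov flow $\Phi^n_t$ on $M_n=M_{E_n}$.

By Lemma \ref{l.twist}, $E_n$ is isomorphic to $(h^n)^*E_0$. \emph{Hence all the manifolds $M_n$ are diffeomorphic.} They have dimension $4k+3$. They are aspherical, because a closed $3$-manifold with an Anosov flow has universal cover $\RR^3$.

The zero section gives a splitting $\pi_1(M_n)=L_n\rtimes\pi_1(B)$, where $L_n\cong\ZZ^{4k}$ is the fundamental group of the fiber.

\begin{lemma}\label{l.char}
Every isomorphism $\pi_1(M_n)\to\pi_1(M_{n'})$ maps $L_n$ onto $L_{n'}$.
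\end{lemma}

\begin{proof}
It suffices to show that $\pi_1(B)$ has no nontrivial finitely generated abelian normal subgroup. Such a subgroup would be free abelian of rank at most $3$, since $B$ is aspherical. In rank one, $B$ would be Seifert fibered \cite{CJ,Ga}. In higher rank, $B$ would be finitely covered by a torus bundle over the circle \cite{HJ}. Thus a finite cover of $B$ would be a circle bundle over a surface or a torus bundle over the circle. By Ghys \cite{Gh} and Plante \cite{Pl}, every Anosov flow on such a manifold is, up to finite covers and orbit equivalence, a geodesic flow or a suspension. It is therefore transitive. This contradicts Proposition \ref{p.double}.
\end{proof}

\subsection{End of the proof of Theorem \ref{t.inf}}

\begin{proof}[Proof of Theorem \ref{t.inf}]
Each closed orbit of $\Phi^n_t$ acts on $L_n$ by conjugation, and so defines a conjugacy class in $GL(4k,\ZZ)$. This class is the monodromy of $E_n$ along the projection of the orbit to $B$. Let $\mathcal A_n$ be the set of all classes obtained in this way. By Lemma \ref{l.char}, if $\Phi^n_t$ and $\Phi^{n'}_t$ are orbit equivalent then $\mathcal A_n=\mathcal A_{n'}$.

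For each $n$ and each $\varrho$, only finitely many classes in $\mathcal A_n$ have spectral radius at most $\varrho$. Indeed, since $E_n$ is hyperbolic, the spectral radius grows at least exponentially with the period. And $\psi_t$ has only finitely many closed orbits of bounded period.

Now consider the closed orbit of $\Phi^n_t$ lying over $\gamma'$ in the zero section. Let $A$ be the monodromy of $E$ along $\gamma'$. It is a hyperbolic element of $\Gamma$ acting on $\CC^2$, so it is semisimple. The class of this orbit is represented by
\[
C_n=\left(A\otimes\mat1{\omega_n(\gamma')}01\right)\oplus A^{\oplus(k-2)} .
\]
The spectral radius of $C_n$ is that of $A$, and does not depend on $n$. Let $C_n^{\mathrm u}$ be the unipotent part in the Jordan decomposition of $C_n$. The greatest common divisor of the entries of $C_n^{\mathrm u}-I$ is $|\omega_n(\gamma')|$. This number is invariant under conjugation in $GL(4k,\ZZ)$, and it tends to infinity by Lemma \ref{l.twist}. So every infinite set of indices $n$ gives infinitely many classes $C_n$, all with the same spectral radius.

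Consequently each set $\mathcal A_{n'}$ contains the class of $C_n$ for only finitely many $n$. Each flow $\Phi^{n'}_t$ is therefore orbit equivalent to only finitely many of the flows $\Phi^n_t$. Since the manifolds $M_n$ are all diffeomorphic, the theorem follows.
\end{proof}

\begin{thebibliography}{BBGRH}
\bibitem[BBGRH]{BBGRH} Barthelm\'e, T.; Bonatti, C.; Gogolev, A.; Rodriguez Hertz, F. \emph{Anomalous Anosov flows revisited.} Proc. London Math. Soc. 122 (2021). Numbering as in arXiv:1712.07755.
\bibitem[BBY]{BBY} B\'eguin, F.; Bonatti, C.; Yu, B. \emph{Building Anosov flows on $3$-manifolds.} Geom. Topol. 21 (2017), 1837--1930.
\bibitem[BC]{BC} Bowden, J.; Colin, V. \emph{On the finiteness of Anosov flows on $3$-manifolds via contact geometry.} arXiv:2609.03700.
\bibitem[CJ]{CJ} Casson, A.; Jungreis, D. \emph{Convergence groups and Seifert fibered $3$-manifolds.} Invent. Math. 118 (1994), 441--456.
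\bibitem[De]{De} Dehornoy, P. \emph{Genus-one Birkhoff sections for geodesic flows.} Ergodic Theory Dynam. Systems 35 (2015), 1795--1813.
\bibitem[Do]{Do} Doering, C. I. \emph{Persistently transitive vector fields on three-dimensional manifolds.} Pitman Res. Notes Math. Ser. 160 (1987), 59--89.
\bibitem[FMP]{FMP} Fenley, S.; Mann, K.; Potrie, R. \emph{Exotic codimension one Anosov flows.} arXiv:2605.25082.
\bibitem[FW]{FW} Franks, J.; Williams, B. \emph{Anomalous Anosov flows.} Lecture Notes in Math. 819, Springer (1980), 158--174.
\bibitem[Ga]{Ga} Gabai, D. \emph{Convergence groups are Fuchsian groups.} Ann. of Math. 136 (1992), 447--510.
\bibitem[Gh]{Gh} Ghys, \'E. \emph{Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles.} Ergodic Theory Dynam. Systems 4 (1984), 67--80.
\bibitem[GL]{GL} Gabai, D.; Li, L. Q. \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic $3$-manifolds.} arXiv:2610.24190.
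\bibitem[Gr]{Gr} Gromov, M. \emph{Three remarks on geodesic dynamics and fundamental group.} Enseign. Math. 46 (2000), 391--402.
\bibitem[HJ]{HJ} Hempel, J.; Jaco, W. \emph{Fundamental groups of $3$-manifolds which are extensions.} Ann. of Math. 95 (1972), 86--98.
\bibitem[JM]{JM} Johnson, D.; Millson, J. \emph{Deformation spaces associated to compact hyperbolic manifolds.} Progr. Math. 67, Birkh\"auser (1987), 48--106.
\bibitem[Ka]{Ka} Katok, S. \emph{Fuchsian groups.} University of Chicago Press, 1992.
\bibitem[La]{La} Labourie, F. \emph{Anosov flows, surface groups and curves in projective space.} Invent. Math. 165 (2006), 51--114.
\bibitem[Ma]{Ma} Ma\~n\'e, R. \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds.} Trans. Amer. Math. Soc. 229 (1977), 351--370.
\bibitem[Pl]{Pl} Plante, J. F. \emph{Anosov flows, transversely affine foliations, and a conjecture of Verjovsky.} J. London Math. Soc. 23 (1981), 359--362.
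\bibitem[PZ]{PZ} Paulet, N.; Zhang, D. \emph{An obstruction to fiberwise Anosov flows over $3$-dimensional Anosov flows.} arXiv:2601.18487.
\bibitem[Sc]{Sc} Scott, P. \emph{Subgroups of surface groups are almost geometric.} J. London Math. Soc. 17 (1978), 555--565.
\bibitem[Sm]{Sm} Smale, S. \emph{Differentiable dynamical systems.} Bull. Amer. Math. Soc. 73 (1967), 747--817.
\bibitem[SS]{SS} Sacker, R. J.; Sell, G. R. \emph{Existence of dichotomies and invariant splittings for linear differential systems I.} J. Differential Equations 15 (1974), 429--458.
\bibitem[To]{To} Tomter, P. \emph{Anosov flows on infra-homogeneous spaces.} Proc. Sympos. Pure Math. XIV, Amer. Math. Soc. (1970), 299--327.
\bibitem[Ve]{Ve} Verjovsky, A. \emph{Codimension one Anosov flows.} Bol. Soc. Mat. Mexicana 19 (1974), 49--77.
\bibitem[YY]{YY} Yang, J.; Yu, B. \emph{Classifying expanding attractors on figure eight knot complement space and non-transitive Anosov flows on Franks--Williams manifold.} arXiv:2004.08921.
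\bibitem[Z1]{Z1} Zhang, D. \emph{New examples of Anosov flows on higher dimensional manifolds which fibre over $3$-dimensional Anosov flows.} arXiv:2210.00052.
\bibitem[Z2]{Z2} Zhang, D. \emph{Tomter's example revisited.} arXiv:2608.11097.
\end{thebibliography}
\end{document}
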